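# An area law for the spectral multiplicity of Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectral multiplicity of Schrödinger operators on open subsets of $\mathbb R^d$, with an arbitrary nonnegative locally integrable potential and measurable elliptic coefficients. Outside a set of energies of logarithmic capacity zero, the number of generalized eigenfunctions visible in a ball grows, along a sequence of radii, at most like the volume divided by the radius. For domains of linear volume growth, the spectrum of multiplicity at least $k$ in a bounded interval is carried by a set of capacity at most $C\exp(-ck^{d/(d-1)})$. The exponent is optimal, and singular continuous spectrum of infinite multiplicity does occur on sets of capacity zero. For exponentially decaying matrices on lattice sets of linear growth we obtain a complete classification up to unitary equivalence.

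**AMS MSC 2020:** 35P05, 47B15, 35J10, 31A15, 81Q10

## 1 Introduction

This paper concerns spectral multiplicity when the parts of a space are joined through interfaces with infinitely many degrees of freedom.

A model example is a thickened star-graph. On a star-graph with $n$ edges and standard interface conditions, a Schrödinger operator has multiplicity at most $n$. Simonov and Woracek [SW1] computed its singular multiplicity and showed that it is at most $n-1$; the case $n=2$ is Kac's theorem [Ka]. Now replace the edges by tubes. A cross-section carries an infinite-dimensional space of Cauchy data, so defect indices give no bound at all.

We treat the operator $A=-\operatorname{div}a\nabla+V$, with Dirichlet conditions, given by the following data:

1. A nonempty open set $\Omega\subseteq\mathbb R^d$, $d\ge2$. The case $\Omega=\mathbb R^d$ is included.
2. A measurable real symmetric matrix function $a$ with $\kappa^{-1}\le a\le\kappa$, where $\kappa\ge1$.
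3. A potential $V\in L^1_{\rm loc}(\Omega)$, $V\ge0$.

In [SW1] it is asked whether, in more complicated geometries, singular continuous spectrum behaves like point spectrum as regards multiplicity. That question was posed for finite rank. We take it up for infinite rank, and find that the dividing line is logarithmic capacity. Informally:

- **(I)** Outside a polar set of energies, that is, a set of capacity zero, the multiplicity seen in a ball of radius $L$ is of order at most $|\Omega\cap B_{4L}|/L$ along a sequence of radii.
- **(II)** If $\Omega$ has linear volume growth, the multiplicity is finite outside a polar set. There is a sharp bound for the size of the spectrum of multiplicity at least $k$.
- **(III)** On polar sets, singular continuous spectrum can have infinite multiplicity, just as eigenvalues can. For lattice operators, a condition on capacities is the only restriction.

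Earlier extensions of Kac's theorem, such as [SW2] and [LM], involve finitely many channels. The Aronszajn–Donoghue theorem has been extended to finite rank in [LT] and to trace class in [LST]. Those results compare the singular spectra of two operators, and in infinite rank they do not bound the multiplicity of either one. Criteria for the absolutely continuous multiplicity of operators with finite hopping range are given in [BST]. Bourgain and Klein [BK] use dimensions of spaces of local solutions to bound the density of states for bounded potentials and $d\le3$. Their argument needs quantitative unique continuation, which is not available for our data. We know of no earlier bound for singular continuous multiplicity in the present setting.

Several of our tools are borrowed. Counting solutions by comparing Gram matrices on concentric balls goes back to Colding and Minicozzi [CM] and Li [Li]. Iterating Caccioppoli's inequality on subspaces of finite codimension is a device of Babuška and Lipton [BL]. The logarithmic potential of the eigenvalues enters much as it does in the Thouless formula, cf. [CS]. For a single Jacobi matrix, the role of capacities of carriers is classical, see [ST] and [Si]. The relation between capacity and widths of classes of analytic functions can be found in [Wi].

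The paper is organized as follows. The rest of this section states the results. Section 2 collects preliminaries. In Section 3 we show that, at energies to the left of the spectrum, the volume spanned by $k$ solutions contracts very quickly. Section 4 is the main part: there we transport this estimate into the spectrum by subharmonicity. Section 5 treats lattice operators, and the appendix contains the examples which show sharpness.

Two problems remain open. We do not know under which hypotheses on a tube Kac's factor $\frac12$ between the singular and the absolutely continuous bound survives. We also do not know whether the set $Z$ in Theorem 1.4 can always be chosen inside $\mathbb Z$.

### Statement of the results

Let $E$ be the projection-valued spectral measure of $A$. Fix a finite scalar measure $\mu$ with the same null sets, and let $N_A$ be the spectral multiplicity function. Write $B_L$ for the open ball of radius $L$ about the origin.

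The measure $\mathbb 1_{B_L}E(\cdot)\mathbb 1_{B_L}$ has a positive trace class density $\omega_L(\lambda)$ with respect to $\mu$, see Lemma 2.1. We define the *multiplicity at scale $L$* by
$$N_A(\lambda,L):=\#\{\text{eigenvalues of }\omega_L(\lambda)\text{ which are}\ \ge e^{-2L}\}.$$
This number increases to $N_A(\lambda)$ as $L\to\infty$.

Let $A_L$ be the Dirichlet restriction of $A$ to $\Omega\cap B_{4L}$, and let $e_1\le e_2\le\dots$ be its eigenvalues. Set
$$v(L):=|\Omega\cap B_{4L}|,\qquad U_L(\lambda):=\frac1{v(L)}\sum_i\log^+\frac1{|\lambda-e_i|}.$$
Fix $\Lambda\ge1$. In Sections 1–4, the constants $c,C>0$ depend only on $d$, $\kappa$ and $\Lambda$. In particular, they do not depend on $\Omega$ or $V$.

**1.1 Theorem.** *For $\mu$-a.a. $\lambda\in[0,\Lambda]$ and all sufficiently large $L$,*
$$N_A(\lambda,L)\le C\,\frac{v(L)}{L}\,\big(1+U_L(\lambda)\big)^{1-1/d}.$$

Multiplicities are defined only up to $E$-null sets. We therefore measure a bounded Borel set $X$ by
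$$\operatorname{cap}_A X:=\inf\{\operatorname{cap}Y:\ Y\text{ Borel},\ E(X\setminus Y)=0\},$$
where $\operatorname{cap}$ is logarithmic capacity.

**1.2 Theorem.** *Let $A$ be given by the data 1–3.*

**(I)** *For every sequence $L_j\to\infty$ and every $t>0$,*
$$\operatorname{cap}_A\Big\{\lambda\in[0,\Lambda]:\ \liminf_{j\to\infty}\frac{L_j\,N_A(\lambda,L_j)}{v(L_j)}>t\Big\}\le C\exp\big(-c\,t^{d/(d-1)}\big).$$
*Moreover, $N_A(\lambda,L)=O(L^{d-1}\log\log L)$ for $\mu$-a.a. $\lambda$ outside a set of Hausdorff dimension zero.*

**(II)** *Let $\rho:=\liminf_{R\to\infty}|\Omega\cap B_R|/R$. If $0<\rho<\infty$, then for all $k\ge1$,*
$$\operatorname{cap}_A\{\lambda\in[0,\Lambda]:\ N_A(\lambda)\ge k\}\le C\exp\big(-c\,(k/\rho)^{d/(d-1)}\big).$$
*In particular, $N_A<\infty$ holds $\mu$-a.e. outside a polar set.*

**(III)** *If $\rho=0$, then $E$ is carried by a polar set.*

Item (II) covers every thickened star-graph with finitely many tubes of bounded width, with arbitrary Dirichlet obstacles inside. Polar sets have Hausdorff dimension zero. Hence the absolutely continuous spectrum has finite multiplicity almost everywhere, and so does every part of the singular continuous spectrum which gives no weight to zero-dimensional sets.

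The next theorem shows that these statements cannot be improved. The open sets constructed in its proof are not connected.

**1.3 Theorem.** *Let $a=I$. There are constants $\Lambda_0$ and $C$, depending only on $d$, such that the following hold.*

**(I)** *If $k/\rho_0\ge C$, there is an $\Omega$ with $\rho\le\rho_0$ whose Dirichlet Laplacian has absolutely continuous multiplicity at least $k$ on an interval in $[0,\Lambda_0]$ of length $\exp(-C(k/\rho_0)^{d/(d-1)})$.*

**(II)** *There is a single operator, with $\rho<\infty$ and $V$ bounded, which for every $k\ge2$ has absolutely continuous multiplicity at least $k$ on an interval in $[0,\Lambda_0]$ of length $\exp(-C(k\log^2k)^{d/(d-1)})$.*

**(III)** *There is an $\Omega$ with $\rho=0$ whose Dirichlet Laplacian has singular continuous spectrum of infinite multiplicity.*

On the lattice we can determine exactly which operators occur.

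**1.4 Theorem.** *Let $d\ge2$, let $T$ be a bounded selfadjoint operator in a separable Hilbert space, and let $R>\|T\|$. Set $c_k:=\operatorname{cap}_T\{N_T\ge k\}$. The following are equivalent.*

*(i) There are constants $C,\gamma>0$ and a set $Z\subseteq\mathbb Z^d$ with $\#(Z\cap B_L)\le CL$ for $L\ge1$, such that $T$ is unitarily equivalent to a matrix in $\ell^2(Z)$ with $|T_{xy}|\le Ce^{-\gamma|x-y|}$.*

*(ii) With terms for which $c_k=0$ read as zero,*
$$\sum_{k\ge1}\frac1{\log(R/c_k)}<\infty.$$

## 2 Preliminaries

### 2.1 Forms and solutions

Put $q(u):=\int a\nabla u\cdot\nabla\bar u+V|u|^2$. For open $G\subseteq\Omega$, let $\mathcal Q(G)$ be the closure of $C_c^\infty(G)$ in the norm $\|u\|_{\mathcal Q}^2:=q(u)+\|u\|^2$. Its elements, extended by zero, belong to $H^1(\mathbb R^d)$. The operators $A$ and $A_L$ are defined by $q$ on $\mathcal Q(\Omega)$ and on $\mathcal Q(\Omega\cap B_{4L})$.

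By the min-max principle and the Li–Yau inequality [LY],
$$n:=\#\{i:\ e_i\le\Lambda+2\}\le C\,v(L).\tag{2.1}$$
We write $P_L(z):=\prod_{i\le n}(z-e_i)$.

We call $u$ a *$z$-solution in $B_R$* if $\theta u\in\mathcal Q(\Omega)$ for all $\theta\in C_c^\infty(B_R)$, and $q(u,\varphi)=z(u,\varphi)$ for all $\varphi\in C_c^\infty(\Omega\cap B_R)$. For real $\theta\in C_c^\infty(B_R)$ we may test with $\theta^2u$. Taking real parts gives Caccioppoli's identity
$$q(\theta u)=\operatorname{Re}z\,\|\theta u\|^2+\int(a\nabla\theta\cdot\nabla\theta)\,|u|^2.\tag{2.2}$$

### 2.2 Generalized eigenfunctions

Let $u\mapsto\hat u$ be a spectral representation of $A$ in $\int^\oplus\mathfrak h_\lambda\,d\mu(\lambda)$, so that $\dim\mathfrak h_\lambda=N_A(\lambda)$. We need the following version of the usual eigenfunction expansion, cf. [Be].

**2.1 Lemma.** *For $\mu$-a.a. $\lambda$ there is an injective linear map $\Psi_\lambda$ from $\mathfrak h_\lambda$ into the space of $\lambda$-solutions in $\mathbb R^d$, such that $\omega_R(\lambda)=(\mathbb 1_{B_R}\Psi_\lambda)(\mathbb 1_{B_R}\Psi_\lambda)^*$ and*
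$$\int_{[0,\Lambda]}\|\mathbb 1_{B_R}\Psi_\lambda\|_{HS}^2\,d\mu(\lambda)\le CR^d.\tag{2.3}$$

*Proof.* Write $\Pi:=E([0,\Lambda])$. By Nash's inequality, $e^{-A}$ maps $L^2$ to $L^\infty$ with norm at most $C$, see [Da, §2.4]. Hence $\|\mathbb 1_{B_R}\Pi\|_{HS}^2\le CR^d$.

For real $\theta\in C_c^\infty(\mathbb R^d)$ and $u\in\operatorname{dom}A$ we have
$$q(\theta u)=\operatorname{Re}(\theta Au,\theta u)+\int(a\nabla\theta\cdot\nabla\theta)|u|^2.$$
Summing over an orthonormal basis of $\operatorname{ran}\Pi$ shows that $\theta\Pi$ is Hilbert–Schmidt as an operator into $\mathcal Q(\Omega)$.

A Hilbert–Schmidt operator on a direct integral has the form $\hat u\mapsto\int K_\lambda\hat u(\lambda)\,d\mu$, with an essentially unique kernel, and its squared norm is $\int\|K_\lambda\|^2_{HS}\,d\mu$. By uniqueness, the kernels belonging to an exhausting sequence of cutoffs and of values of $\Lambda$ fit together as $K_\lambda=\theta\Psi_\lambda$. This gives (2.3) and the formula for $\omega_R$.

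The identity $q(u,\varphi)=(Au,\varphi)$, used for all $u\in\operatorname{ran}\Pi$ and a countable dense set of test functions $\varphi$, shows that $\operatorname{ran}\Psi_\lambda$ consists of $\lambda$-solutions for a.a. $\lambda$. Finally, $\hat f(\lambda)=(\mathbb 1_{B_R}\Psi_\lambda)^*f$ when $f$ is supported in $B_R$. As $f$ runs through a countable dense set of functions with bounded support, these vectors are total in $\mathfrak h_\lambda$ for a.a. $\lambda$. Thus $\Psi_\lambda$ is injective. ∎

So $N_A(\lambda,L)$ counts the singular values of $\mathbb 1_{B_L}\Psi_\lambda$ which are at least $e^{-L}$. It is nondecreasing in $L$, and by injectivity its limit is $N_A(\lambda)$.

### 2.3 Capacity

We use the following classical facts, see [Ra] and, for (C4), [Lu].

- **(C1)** If $P$ is monic of degree $n\ge1$, then $\operatorname{cap}\{|P|\le\varepsilon^n\}=\varepsilon$.
- **(C2)** Capacity is continuous along increasing unions of Borel sets. Countable unions of polar Borel sets are polar.
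- **(C3)** A Borel set $X\subseteq\mathbb R$ has Lebesgue measure at most $4\operatorname{cap}X$.
- **(C4)** (Cartan's lemma.) For each $\alpha>0$, the set in (C1) can be covered by discs whose radii satisfy $\sum r_i^\alpha\le e(2\varepsilon)^\alpha$.

## 3 Contraction of volumes

In a Hilbert space, $\|f_1\wedge\dots\wedge f_k\|^2$ is the Gram determinant of $f_1,\dots,f_k$.

**3.1 Proposition.** *There is a constant $C_1=C_1(d,\kappa)$ with the following property. Let $\operatorname{Re}z\le-1$, $L\ge1$ and $0<h\le1$, and let $u_1,\dots,u_k\in\mathcal Q(\Omega)$ be $z$-solutions in $B_{3L}$. Then*
$$\|\mathbb 1_{B_L}u_1\wedge\dots\wedge\mathbb 1_{B_L}u_k\|\le\exp\Big(-\frac{kL}h+C_1\frac{v(L)}{h^d}\Big)\prod_{i=1}^k\|u_i\|_{H^1},$$
*where the norm on the left is formed in $L^2$.*

*Proof.* Set $m:=\lceil L/h\rceil$ and $r_j:=L+jh$ for $0\le j\le m$, so that $r_m\le3L$. Write $b_j(u):=\int_{B_{r_j}}|\nabla u|^2+|u|^2$.

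*Step 1; One shell.* Divide $\mathbb R^d$ into cubes of side $\varepsilon h$, where $\varepsilon<1/(3\sqrt d)$ is chosen below. For $j<m$, let $\mathcal C_j$ be the set of cubes which meet $\{r_j+h/3\le|x|\le r_j+2h/3\}$. These cubes lie in $B_{r_{j+1}}\setminus B_{r_j}$.

Call a cube $Q$ *heavy* if $|Q\cap\Omega|>|Q|/2$, and let $p_j$ be the number of heavy cubes in $\mathcal C_j$. The shells are disjoint, so
$$\sum_{j<m}p_j\le2v(L)(\varepsilon h)^{-d}.\tag{3.1}$$

Let $u$ be a linear combination of the $u_i$ which has mean zero on every heavy cube of $\mathcal C_j$. On each other cube, $u$ vanishes on at least half of the volume. In both cases Poincaré's inequality gives
$$\int_Q|u|^2\le C_d(\varepsilon h)^2\int_Q|\nabla u|^2,\qquad Q\in\mathcal C_j.$$
Choose $\theta\in C_c^\infty(B_{r_j+2h/3})$ with $\theta=1$ on $B_{r_j+h/3}$ and $|\nabla\theta|\le6/h$. Since $\operatorname{Re}z\le-1$ and $V\ge0$, identity (2.2) yields
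$$b_j(u)\le\kappa\big(q(\theta u)+\|\theta u\|^2\big)\le\kappa^2\int|\nabla\theta|^2|u|^2\le36\kappa^2C_d\,\varepsilon^2\,b_{j+1}(u).$$
Fix $\varepsilon=\varepsilon(d,\kappa)$ so that the last factor in front of $b_{j+1}(u)$ is at most $e^{-2}$.

*Step 2; Multiplying determinants.* Regard $b_j$ as a nonnegative Hermitian form in the coefficients of $u=\sum\xi_iu_i$. We have $b_j\le b_{j+1}$ on $\mathbb C^k$. By Step 1, $b_j\le e^{-2}b_{j+1}$ on a subspace of codimension at most $p_j$. The min-max principle gives
$$\det b_j\le e^{-2(k-p_j)}\det b_{j+1}.$$
This is trivially true also when $p_j\ge k$ or when $b_{j+1}$ is degenerate.

Multiply these inequalities over $j<m$ and use (3.1). The Gram determinant in $L^2(B_L)$ is at most $\det b_0$, and Hadamard's inequality gives $\det b_m\le\prod\|u_i\|_{H^1}^2$. The assertion follows with $C_1=2\varepsilon^{-d}$. ∎

Using determinants matters here. Imposing the linear conditions of all shells at once would require $k$ to be comparable to a volume. Proposition 3.1 is already effective when $k$ exceeds the average number of conditions in a single shell.

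## 4 Estimate of the multiplicity

The following statement holds at every energy. It contains the essential part of Theorem 1.1.

**4.1 Proposition.** *Let $\lambda\in[0,\Lambda]$ and $L\ge1$. Let $\mathcal V\subseteq L^2(B_{4L})$ be a space of $\lambda$-solutions in $B_{4L}$, of finite dimension $k\ge1$, such that*
$$\|\psi\|_{L^2(B_{4L})}\le e^{2L}\|\psi\|_{L^2(B_L)},\qquad\psi\in\mathcal V.$$
*Then $k\le C\,v(L)L^{-1}(1+U_L(\lambda))^{1-1/d}$.*

### Stage 1: Counting solutions

*Proof of Proposition 4.1.* We may assume that $\lambda\notin\sigma(A_L)$, since otherwise $U_L(\lambda)=\infty$. Abbreviate $v:=v(L)$ and $t:=kL/v$. We may also assume that $t\ge2C_1$. Set $h:=(2C_1/t)^{1/(d-1)}$. Then $h\le1$, and
$$D:=\frac{kL}h-C_1\frac v{h^d}=\frac{vt}{2h}=c\,v\,t^{d/(d-1)}.\tag{4.1}$$

*Step 1; Continuation in the energy.* Choose a basis $\psi_1,\dots,\psi_k$ of $\mathcal V$ which is orthonormal in $L^2(B_L)$. Let $\chi\in C_c^\infty(B_{4L})$ satisfy $0\le\chi\le1$, $\chi=1$ on $B_{3L}$ and $|\nabla\chi|\le2$. The functions $w_i:=\chi\psi_i$ belong to $\mathcal Q(\Omega\cap B_{4L})$, and (2.2) gives $\|w_i\|_{\mathcal Q}\le Ce^{2L}$. Define
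$$u_i(z):=w_i+(z-\lambda)(A_L-z)^{-1}w_i.$$
For $\varphi\in C_c^\infty(\Omega\cap B_{3L})$ we have
$$q(u_i(z),\varphi)-z(u_i(z),\varphi)=(\lambda-z)(w_i,\varphi)+(z-\lambda)(w_i,\varphi)=0.$$
So $u_i(z)$ is a $z$-solution in $B_{3L}$. By the spectral theorem,
$$\|u_i(z)\|_{\mathcal Q}\le Ce^{2L}\Big(1+\frac{|z-\lambda|}{\operatorname{dist}(z,\sigma(A_L))}\Big).\tag{4.2}$$

*Step 2; Removing the poles.* Consider the meromorphic vector-valued function
$$F(z):=\mathbb 1_{B_L}u_1(z)\wedge\dots\wedge\mathbb 1_{B_L}u_k(z).$$
Since $u_i(\lambda)=w_i$, we have $\|F(\lambda)\|=1$.

At an eigenvalue of $A_L$ of multiplicity $p$, each factor has at most a simple pole. All the residues lie in one space of dimension at most $p$, so an exterior product of more than $p$ of them vanishes. The pole of $F$ therefore has order at most $p$, however large $k$ is. Consequently $P_LF$ is holomorphic in $|z|<\Lambda+2$, and
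$$\phi(z):=\log\|P_L(z)F(z)\|$$
is subharmonic there.

*Step 3; Estimates on a circle.* The eigenvalues of $A_L$ cut $(\Lambda+1,\Lambda+2)$ into at most $n+1$ intervals. Let $r$ be the midpoint of a longest one. On the circle $|z|=r$ we have $\operatorname{dist}(z,\sigma(A_L))\ge1/(2n+2)$ and $|P_L(z)|\le(2\Lambda+4)^n$. By (2.1), $n\le Cv\le CL^d$. Hence (4.2) and Hadamard's inequality give
$$\phi(z)\le Cv+CkL,\qquad|z|=r.$$
On the arc where $\operatorname{Re}z\le-1$, Proposition 3.1 improves this to
$$\phi(z)\le Cv+CkL-D.$$
Since $r>2$, this arc is at least one third of the circle. The Poisson kernel at $\lambda$ is at least $(r-\lambda)/(r+\lambda)\ge1/(2\Lambda+2)$. So the arc has harmonic measure at least $1/(6\Lambda+6)$ at $\lambda$, and
$$\phi(\lambda)\le Cv+CkL-\frac D{6\Lambda+6}.$$

*Step 4; Conclusion.* On the other hand, $\phi(\lambda)=\log|P_L(\lambda)|\ge-vU_L(\lambda)$. Dividing by $v$ and using (4.1), we obtain
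$$c\,t^{d/(d-1)}\le U_L(\lambda)+C+Ct.$$
Since $d/(d-1)>1$, this implies $t\le C(1+U_L(\lambda))^{1-1/d}$. ∎

### Stage 2: Passing to the spectral measure

*Proof of Theorem 1.1.* By (2.3) and the Borel–Cantelli lemma, for $\mu$-a.a. $\lambda\in[0,\Lambda]$ we have $\|\mathbb 1_{B_{4L}}\Psi_\lambda\|\le e^{L-1}$ for all large integers $L$. Hence $\|\mathbb 1_{B_{4L}}\Psi_\lambda\|\le e^L$ for all large real $L$.

Let $\mathfrak v\subseteq\mathfrak h_\lambda$ be spanned by the singular vectors of $\mathbb 1_{B_L}\Psi_\lambda$ whose singular values are at least $e^{-L}$. For $\xi\in\mathfrak v$,
$$\|\Psi_\lambda\xi\|_{L^2(B_{4L})}\le e^L\|\xi\|\le e^{2L}\|\Psi_\lambda\xi\|_{L^2(B_L)}.$$
Proposition 4.1 therefore applies to the restriction of $\Psi_\lambda\mathfrak v$ to $B_{4L}$. This space has dimension $N_A(\lambda,L)$. ∎

### Stage 3: The exceptional sets

*Proof of Theorem 1.2.* For $s>0$, consider the compact set
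$$K_L(s):=\{\lambda\in[0,\Lambda]:\ U_L(\lambda)\ge s\}.$$
If it is nonempty, then $n\ge1$. By (2.1), on this set
$$|P_L(\lambda)|\le(\Lambda+2)^ne^{-v(L)s}\le\big((\Lambda+2)e^{-cs}\big)^n.\tag{4.3}$$
So (C1) gives $\operatorname{cap}K_L(s)\le(\Lambda+2)e^{-cs}$.

*Item (I).* For bounded $t$ the estimate holds after enlarging $C$. For large $t$, put $s:=(t/C)^{d/(d-1)}-1$, with the constant $C$ of Theorem 1.1. Up to an $E$-null set, the set in question is contained in
$$\bigcup_m\bigcap_{j\ge m}K_{L_j}(s).$$
This union is increasing, so by (C2) its capacity is at most $(\Lambda+2)e^{-cs}$.

For the second assertion take $L_j=2^j$ and $s_j=(\log j)^{d/(d-1)}$. Then $\sum_je^{-\alpha cs_j}<\infty$ for every $\alpha>0$. By (4.3) and (C4), the set of points lying in infinitely many $K_{L_j}(s_j)$ has Hausdorff dimension zero. For $\mu$-a.a. other points of $[0,\Lambda]$, Theorem 1.1 gives $N_A(\lambda,2^j)\le C2^{j(d-1)}\log j$ for large $j$. Now use monotonicity in $L$, and let $\Lambda$ run through the positive integers.

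*Items (II) and (III).* Choose $L_j\to\infty$ with $v(L_j)/L_j\to4\rho$. If $N_A(\lambda)\ge k$, then $N_A(\lambda,L_j)\ge k$ for large $j$. For $\rho>0$, apply (I) with $t=k/(5\rho)$. For $\rho=0$, apply it with $k=1$ and arbitrarily large $t$.

If $\operatorname{cap}_AX=0$, intersecting a sequence of admissible sets $Y$ shows that $X$ lies in a polar set up to an $E$-null set. This proves the statements about polar sets. ∎

## 5 Exponentially decaying matrices

Both conditions in Theorem 1.4 are unchanged when $T$ is multiplied by a positive number, and (ii) does not depend on $R$. We may thus assume that $\sigma(T)\subseteq J:=[-\frac14,\frac14]$ and $R=1$. In this section $\mu$ is a scalar spectral measure of $T$, and $\mu_k:=\mathbb 1_{\{N_T\ge k\}}\cdot\mu$.

### 5.1 Carriers and energy

For a measure $\nu$ on $J$ write
$$u_\nu(x):=\int\log\frac1{|x-y|}\,d\nu(y),\qquad I(\nu):=\int u_\nu\,d\nu.$$
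For Borel sets $X\subseteq J$ put $W(X):=1/\log(1/\operatorname{cap}X)$. This is the supremum of $1/I(\nu)$ over probability measures carried by $X$. We use the following facts, see [La] and [Ra].

- $W$ is countably subadditive.
- The energy is a positive definite quadratic form, and the positive measures of finite energy on $J$ are complete in the energy norm.
- The set $\{u_\nu=\infty\}$ is polar, and $W(\{u_\nu\ge s\})\le I(\nu)/s^2$ for $s>0$.
- The restriction of $u_\nu$ to the complement of a suitable relatively open set of arbitrarily small capacity is continuous.

For a finite measure $\sigma$ on $J$, let $w(\sigma)$ be the supremum of $1/I(\nu)$ over probability measures $\nu\ll\sigma$, and set $w(0):=0$. By monotone convergence it is enough to admit bounded densities.

**5.1 Lemma.** *For every $\varepsilon>0$, the measure $\sigma$ is carried by a countable union of compact sets $K_i\subseteq J$ with $\sum_iW(K_i)\le w(\sigma)+\varepsilon$. Moreover, $w(\sigma)$ is the infimum of $W(X)$ over all carriers $X$ of $\sigma$.*

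*Proof.* First let $w(\sigma)=0$. The restriction of $\sigma$ to $\{u_\sigma\le M\}$ has finite energy, so it vanishes for every $M$. Thus $\sigma$ is carried by a polar set. By inner regularity it is carried by countably many compact polar sets.

Now let $w(\sigma)>0$. By the parallelogram law, a minimizing sequence of probability measures $\nu\ll\sigma$ converges in energy to a measure $\nu_*$ with $I(\nu_*)=I_*:=1/w(\sigma)$. Convexity gives $\int u_{\nu_*}\,d\nu\ge I_*$ for every probability measure $\nu\ll\sigma$ of finite energy. By the first case, the part of $\sigma$ on $\{u_{\nu_*}<I_*\}$ is carried by a polar set. The complementary set satisfies $W(\{u_{\nu_*}\ge I_*\})\le w(\sigma)$.

Remove a small relatively open set off which $u_{\nu_*}$ is continuous. We find that $\sigma$ is carried by $K_1\cup O_1$, where $K_1$ is compact, $W(K_1)\le w(\sigma)$ and $W(O_1)\le\varepsilon/2$. Repeat this with the restriction of $\sigma$ to $O_1\setminus K_1$ and with $\varepsilon/4$, and so on. The part of $\sigma$ which is never covered is carried by sets of arbitrarily small capacity, so the first case applies to it.

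The last assertion follows from subadditivity and from the inequality $w(\sigma)\le W(X)$, which holds for every carrier $X$. ∎

Thus condition (ii) of Theorem 1.4 says that $\sum_kw(\mu_k)<\infty$.

**5.2 Lemma.** *Let $\iota_\sigma$ be the restriction map from the Hardy space $H^2$ of the unit disc to $L^2(\sigma)$. Then*
$$\liminf_{t\to\infty}t^{-2}\log\det(1+e^{2t}\iota_\sigma^*\iota_\sigma)\ge w(\sigma).$$

*Proof.* The operator $\iota_\sigma\iota_\sigma^*$ has kernel $(1-xy)^{-1}$. Cauchy's determinant formula gives
$$\det\Big[\frac1{1-x_ix_j}\Big]_{i,j=1}^n=\frac{\prod_{i\ne j}|x_i-x_j|}{\prod_{i,j}(1-x_ix_j)}\ge\prod_{i\ne j}|x_i-x_j|,$$
because $\sum_{i,j}\log(1-x_ix_j)=-\sum_{p\ge1}p^{-1}(\sum_ix_i^p)^2\le0$.

Let $\nu\le M\sigma$ be a probability measure of finite energy. Keep only the $n$-th term of the Fredholm series, and apply Jensen's inequality:
$$\det(1+e^{2t}\iota_\sigma\iota_\sigma^*)\ge\frac{e^{2tn}}{M^n\,n!}\,e^{-n(n-1)I(\nu)}.$$
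For $n=\lfloor t/I(\nu)\rfloor$, the logarithm of the right side is $t^2/I(\nu)-O(t\log t)$. ∎

### 5.2 The classification

*Proof of Theorem 1.4.* We first prove that (i) implies (ii).

*Step 1; Generators.* Let $X$ be multiplication by $\gamma|x|/2$ in $\ell^2(Z)$. By Schur's test, $T_X:=e^XTe^{-X}$ is bounded. After rescaling $T$ we may assume that also $\|T_X\|\le\frac14$.

Fix $k$. For $j=1,\dots,k$ let $g_j:=\sum_xe^{-\gamma|x|}\xi_{j,x}\delta_x$, with independent standard complex Gaussian coefficients $\xi_{j,x}$. Almost surely $g_j\in\operatorname{dom}e^X$.

For $\mu$-a.a. $\lambda$, the vectors $\hat\delta_x(\lambda)$ are total in the spectral fibre. So the $\hat g_j(\lambda)$ are independent nondegenerate Gaussian vectors, and the first $\min(k,N_T(\lambda))$ of them are almost surely linearly independent. By Fubini's theorem we can fix a realization for which this holds $\mu$-a.e.

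Let $Q_j$ be the orthogonal projection onto the complement of the reducing subspace generated by $g_1,\dots,g_{j-1}$. The spectral measure $\sigma_j$ of $Q_jg_j$ is then equivalent to $\mu_j$.

*Step 2; Upper bound.* Define $\Phi:(H^2)^k\to\ell^2(Z)$ by
$$\Phi(f_1,\dots,f_k):=\sum_jf_j(T)g_j=e^{-X}\sum_jf_j(T_X)e^Xg_j.$$
Thus $\Phi=e^{-X}S$ with $S$ bounded. The linear growth of $Z$ gives
$$\log\det(1+e^{2t}\Phi^*\Phi)\le\sum_{x\in Z}\log\big(1+\|S\|^2e^{2t-\gamma|x|}\big)\le C_0t^2+O(t).$$
Here $C_0$ depends only on $Z$ and $\gamma$. The number $k$ and the norm of $S$ affect only the error term.

*Step 3; Lower bound.* Let $f$ run through the first $m$ monomials in each of the $k$ copies of $H^2$, one copy after another. The Gram determinant of the vectors $f\oplus e^t\Phi f$ is the product of the squared distances of each vector from the span of its predecessors.

For a vector of the $j$-th group, project onto the direct sum of the $j$-th copy of $H^2$ and $\operatorname{ran}Q_j$. This does not increase the distance, and it annihilates all earlier groups. Since $\|Q_jf(T)g_j\|=\|\iota_{\sigma_j}f\|$, letting $m\to\infty$ gives
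$$\det(1+e^{2t}\Phi^*\Phi)\ge\prod_{j=1}^k\det(1+e^{2t}\iota_{\sigma_j}^*\iota_{\sigma_j}).$$
Lemma 5.2 and Step 2 now yield $\sum_{j\le k}w(\mu_j)\le C_0$. As $k$ is arbitrary, (ii) follows.

*Step 4; The converse.* Assume (ii). The operator $T$ is the orthogonal sum of the multiplication operators in the spaces $L^2(\mu_k)$. Apply Lemma 5.1 to $\mu_k$ with $\varepsilon=2^{-k}$, and split each $\mu_k$ accordingly. This represents $T$ as an orthogonal sum of operators $T_i$ with simple spectrum, where $\sigma(T_i)\subseteq K_i$, the sets $K_i$ are compact, and $\sum_iW(K_i)<\infty$. Put
$$M_i:=\min\{2^i,\ 1/(2W(K_i))\}.$$
Then $\sum_i1/M_i<\infty$.

Write $T_i$ as a finite or infinite Jacobi matrix, with off-diagonal entries $a_{i,m}\in(0,\frac14]$. The product $a_{i,1}\cdots a_{i,n}$ is the least norm of a monic polynomial of degree $n$ in $L^2$ of a probability measure on $K_i$. The Chebyshev constant of $K_i$ equals its capacity. Hence there is an $n_i$ such that
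$$\sum_{m\le n}\log(1/a_{i,m})\ge M_in\qquad\text{for }n\ge n_i.$$
For a finite matrix, let $n_i$ be its size.

Place the $n$-th basis vector of $T_i$, $n=0,1,\dots$, at the lattice point
$$\Big(\lceil M_i(n_i+1)\rceil+\sum_{m\le n}\lceil\log(1/a_{i,m})\rceil,\ i,\ 0,\dots,0\Big).$$
Let $Z$ be the set of these points. The resulting matrix satisfies $|T_{xy}|\le e\cdot e^{-|x-y|}$. The $i$-th row of points misses $B_L$ if $L\le M_i(n_i+1)$. Otherwise it has at most $n_i+1+L/M_i\le2L/M_i$ points there. So $\#(Z\cap B_L)\le2L\sum_i1/M_i$. ∎

## Appendix A. Examples

Here we prove Theorem 1.3. Throughout, $a=I$, constants depend only on $d$, and $\mathbf e$ is the first unit vector.

For small $r>0$ set $\ell:=r^{1-d}$. Let $G_r$ be the union of the open cylinder of radius $r$ about the axis $\mathbb R\mathbf e$ and the open unit balls centred at $\ell\mathbb Z\,\mathbf e$. In any ball of radius $L\ge\ell$, the set $G_r$ has volume at most $Cr^{d-1}L$.

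**A.1 Lemma.** *There are constants $\Lambda_1$ and $C$ such that, for small $r$, the Dirichlet Laplacian on $G_r$ has absolutely continuous multiplicity at least one on an interval of length $\exp(-Cr^{-d})$ whose left endpoint lies in $[0,\Lambda_1]$.*

*Proof.* Let $p_t$ be the Dirichlet heat kernel of $G_r$, and let $E_n(\vartheta)$ be its Floquet eigenvalues. The Floquet decomposition gives
$$\int_{G_r\cap\{|x_1|<\ell/2\}}p_t(x,x+\ell\mathbf e)\,dx=\sum_n\frac1{2\pi}\int_0^{2\pi}e^{-tE_n(\vartheta)}e^{i\vartheta}\,d\vartheta.\tag{A.1}$$
We take $m:=\lceil4\ell/r\rceil=\lceil4r^{-d}\rceil$ and $t:=m+1$.

If a ball of radius $s$ lies in $G_r$, domain monotonicity gives $p_\tau(x,y)\ge cs^{-d}e^{-C\tau/s^2}$ for $\tau\ge s^2$ and $x,y$ in the concentric ball of radius $s/2$. In the Chapman–Kolmogorov formula, make $m$ steps of duration $r^2$ through the balls of radius $r/4$ centred at $j\ell\mathbf e/m$, $0\le j\le m$. Spend the remaining time, which is at least $1$, in the unit ball about $\ell\mathbf e$. The left side of (A.1) is therefore at least
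$$c^{m+1}r^de^{-Ct}\ge e^{-C_0t}.$$

Let $[\alpha_n,\alpha_n+w_n]$ be the range of $E_n$. The $n$-th term on the right of (A.1) has modulus at most $e^{-t\alpha_n}\min(1,tw_n)$. Comparison with the Neumann eigenvalues of the box $(-\ell/2,\ell/2)\times(-1,1)^{d-1}$ gives $\sum_ne^{-\alpha_n}\le C\ell\le Ct$.

Put $\Lambda_1:=C_0+2$. The terms with $\alpha_n>\Lambda_1$ contribute at most $Ct\,e^{-(t-1)\Lambda_1}$, which is less than $\frac12e^{-C_0t}$ for small $r$. There are at most $Ct$ other terms. So one of them has $w_n\ge ct^{-2}e^{-C_0t}$.

The function $E_n$ is continuous and piecewise analytic. Its nonconstant pieces produce absolutely continuous multiplicity at least one almost everywhere on its range. ∎

**A.2 Example** (Optimality for each $k$). Take $k$ disjoint parallel translates of $G_r$, with $r^{d-1}=c\rho_0/k$ and $c$ small. Then $\rho\le\rho_0$, and the multiplicity is at least $k$ on the interval from Lemma A.1. This proves Theorem 1.3 (I). By (C3), every carrier of this part of the spectrum has capacity at least one quarter of the length of the interval.

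**A.3 Example** (One operator for all $k$). For $j\ge j_0$, with $j_0$ large, let $r_j^{d-1}:=1/(j\log^2j)$. Take disjoint translates of the sets $G_{r_j}$, the $j$-th one at distance at least $r_j^{1-d}$ from the origin. Their union satisfies
$$|\Omega\cap B_L|\le CL\sum_jr_j^{d-1}\le CL.$$
On the $j$-th component let $V$ be the constant in $[0,\Lambda_1]$ which moves the left endpoint of the interval from Lemma A.1 to $\Lambda_1$. The intervals are then nested, and Theorem 1.3 (II) follows.

**A.4 Example** (Singular continuous spectrum of infinite multiplicity). We construct increasing bounded connected Lipschitz domains $D_n$. Each consists of $2^n$ unit balls centred on the axis and joined by thin cylinders.

Let $D_0:=B_1$, and let $f$ be its normalized Dirichlet ground state. If the rightmost centre in $D_n$ is $y_n\mathbf e$, reflect $D_n$ in the hyperplane $x_1=y_n+4^{n+1}$. Obtain $D_{n+1}$ by joining $y_n\mathbf e$ to its mirror image with a cylinder of radius $\delta_n$. Denote by $\sigma_n$ the spectral measure of $f$ for the Dirichlet Laplacian on $D_n$.

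Decomposing into even and odd functions gives $\sigma_{n+1}=\frac12(\sigma^N+\sigma^D)$. Here $\sigma^N$ and $\sigma^D$ belong to the left half of $D_{n+1}$, with a Neumann or a Dirichlet condition on the end disc.

As $\delta_n\to0$, a function of bounded energy has squared $L^2$-norm $O(\delta_n^2)$ in the added part of the cylinder, and weak limits of such functions lie in $H_0^1(D_n)$. So the eigenvalues and eigenprojections of both half-problems converge to those of $D_n$.

The $j$-th eigenvalue of the Neumann half-problem is strictly smaller than the $j$-th eigenvalue of the Dirichlet half-problem. Indeed, equality in the min-max principle would give a common eigenfunction. Its Cauchy data on the end disc would vanish, contradicting unique continuation for the Laplacian.

For small $\delta_n$, each of finitely many given simple eigenvalues of $D_n$ therefore splits into two simple eigenvalues, each carrying nearly half of its mass. By induction we can arrange that $D_n$ has $2^n$ simple eigenvalues whose $\sigma_n$-masses lie strictly between $2^{-n-1}$ and $2^{-n+1}$. Surround them by disjoint open intervals $J_{n,i}$ so small that
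$$\sigma(J_{n,i})>2^{-n-1},\qquad\sigma(\overline{J_{n,i}})<2^{-n+1}\tag{A.2}$$
holds for $\sigma=\sigma_n$.

For fixed $n$, (A.2) is an open condition in the weak topology. Also, $\sigma_{m+1}\to\sigma_m$ weakly as $\delta_m\to0$. Choosing the radii successively small enough, we ensure that the weak limit $\sigma$ of the $\sigma_m$ satisfies (A.2) for every $n$, and that the cylinders have finite total volume. By monotone convergence of forms, $\sigma$ is the spectral measure of $f$ on $D:=\bigcup_nD_n$.

The set of points lying in $\bigcup_iJ_{n,i}$ for infinitely many $n$ has $\sigma$-measure at least $\frac12$, and it contains no atom. So $\sigma$ has a nonzero continuous part. We have $|D\cap B_L|\le C\sqrt L$ for $L\ge1$. By Theorem 1.2 (III), this continuous part is carried by a polar set, and hence is singular.

Finally, let $\Omega$ be the union of the translates of $D$ by the vectors $(0,4^j,0,\dots,0)$, $j\ge1$. Then $|\Omega\cap B_L|=O(\sqrt L\log L)$, and the singular continuous spectrum has infinite multiplicity. This proves Theorem 1.3 (III).
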